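\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath,amssymb}
\usepackage[english]{babel}

\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\begin{document}

\centerline{\bf Omitted values of mappings with bounded distortion}
\centerline{\bf on the Heisenberg group}
\vskip 0.5cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{ABSTRACT.}
\bigskip
{\small We prove that every finite subset of the first Heisenberg group is the exact set of omitted values of an entire mapping with bounded distortion. This is the Heisenberg counterpart of Rickman's theorem on the sharpness of the Picard theorem in $\mathbb R^3$. We also construct an analogue of the exponential function. The proofs rest on an extension theorem for branched contact immersions.}
\vskip 0.5cm

\centerline{\bf Introduction}
\vskip 0.5cm

Let $\mathbb H$ be the first Heisenberg group. A continuous mapping $f:\mathbb H\to\mathbb H$ of the class $W^1_{4,\loc}$ has {\it bounded distortion} (is quasiregular) if
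$$
|D_Hf(p)|^4\leq K\,J(p,f)\quad\text{almost everywhere.}
$$
We determine which sets such a mapping can omit.

In $\mathbb R^n$, $n\geq3$, the answer is known. The mapping of Zorich [29] omits one point. Rickman proved that a nonconstant entire mapping with bounded distortion omits only finitely many points [24], and that in $\mathbb R^3$ any finite set can be omitted [25]. Drasin and Pankka [8] extended the latter theorem to all $n\geq 3$.

On Carnot groups the known results are restrictions on the omitted set. Ukhlov and Vodopyanov [26, Theorem~A] showed that it has capacity zero, for a class of open discrete mappings on any Carnot group. Heinonen and Holopainen [19] proved that it is finite on groups of $H$-type. Their additional regularity assumption is not needed on $\mathbb H$ by the work of Dairbekov [5]; see also the value distribution theory of Markina and Vodop'yanov [21].

Examples are scarce, because a mapping must preserve the contact structure and the Euclidean piecewise linear constructions do not. The known branched examples come from winding mappings and conformal traps [2,\,12,\,19]; see [13] for mappings into other sub-Riemannian manifolds. We know of no earlier nonconstant mapping $\mathbb H\to\mathbb H$ with bounded distortion which omits even one point.

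Our main results are the converse of the Picard theorem

\vskip 0.3cm
{\bf Theorem~A.} For every finite set $E\subset\mathbb H$ there is a locally Lipschitz, open and discrete mapping $f:\mathbb H\to\mathbb H$ with bounded distortion such that $f(\mathbb H)=\mathbb H\setminus E$.
\vskip 0.3cm

\noindent and the existence of an exponential mapping

\vskip 0.3cm
{\bf Theorem~B.} There is a mapping $f$ of $\mathbb H$ onto $\mathbb H\setminus\{0\}$ with bounded distortion such that $C^{-1}2^x\leq\|f(x,y,t)\|\leq C2^x$.
\vskip 0.3cm

Thus the omitted sets of nonconstant entire mappings are precisely the finite sets. The proof uses three-dimensional contact topology and does not cover the higher Heisenberg groups. Its principal tool is the following theorem, whose terms are defined below.

\vskip 0.3cm
{\bf Theorem~C.} Let $Y\subset\mathbb H$ be a compact connected domain with smooth boundary, and let $f$ be a contact immersion of a neighborhood of $\partial Y$ into $S^3$. Suppose that near $\partial Y$ it is homotopic to the inclusion through smooth, not necessarily contact, immersions. Then some branched contact immersion $Y\to S^3$ coincides with $f$ near $\partial Y$.
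\vskip 0.3cm

Theorem~C gives mappings $\mathbb H\to S^3$ which have a prescribed large-scale behavior, but still take the forbidden values inside many small balls. We remove these balls and glue their boundaries in pairs. This adds handles to the source, and we cancel the handles by Legendrian surgery without creating new preimages of the forbidden values. The pairing is governed by a mapping of $\mathbb H$ onto a tree, which is built from domains with a common boundary.

Domains of this kind (lakes of Wada) also underlie the Euclidean constructions [8,\,23,\,25]. Theorem~C is related to the extension theorems of Berstein and Edmonds [3], and to Giroux's theorem [15] that closed contact three-manifolds are contact branched covers of $S^3$. The realization of a surgery by a change of the branch set goes back to Montesinos [22]; for its contact version see [18].

We write points of $\mathbb H$ as $(z,t)$, $z=x+iy=re^{i\vartheta}$, with the product
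$$
(z,t)(z',t')=(z+z',\,t+t'+yx'-xy').
$$
The horizontal fields $X_1=\partial_x+y\partial_t$, $X_2=\partial_y-x\partial_t$ span the kernel of $\theta=dt+r^2d\vartheta$. We use the dilations $\delta_\lambda(z,t)=(\lambda z,\lambda^2t)$, the lattice $\mathbb Z^3$, the norm $\|(z,t)\|=(|z|^4+4t^2)^{1/4}$, and the metric $d(p,p')=\|p^{-1}p'\|$. The space $\mathbb H\cup\{\infty\}$ is conformally identified with the sphere $S^3\subset\mathbb C^2$, whose contact form is $r_1^2d\vartheta_1+r_2^2d\vartheta_2$, where $z_j=r_je^{i\vartheta_j}$. M\"obius transformations are the elements of $PU(2,1)$.

All contact manifolds are three-dimensional and cooriented, and contact mappings preserve the coorientation. The winding mapping
$$
w_k(re^{i\vartheta},t)=(k^{-1/2}re^{ik\vartheta},t)
$$
preserves $\theta$ off the vertical axis, and its horizontal singular values are $k^{\pm1/2}$. A {\it branched contact immersion}, briefly a {\it branched immersion}, is a mapping $f$ which near each point equals some $w_k$, $k\geq1$, in smooth contact charts. It is open, discrete and locally Lipschitz, and its distortion is locally bounded. Its branch set $B_f$ is a smooth curve, which we require to avoid the boundary of the source. Examples are the mappings $W_{k,l}:S^3\to S^3$ (cf.\ [12]) which send $(z_1,z_2)$ to the unit vector in the direction of
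$$
(k^{-1/2}r_1e^{ik\vartheta_1},\ l^{-1/2}r_2e^{il\vartheta_2}).
$$

We use freely the neighborhood, approximation and isotopy extension theorems for Legendrian (that is, horizontal) and transverse curves [14, Chapters 2, 3]. A {\it contact $(\pm1)$-surgery} on a Legendrian knot replaces its standard neighborhood by the tight solid torus with surgery coefficient $\pm1$ relative to the contact framing. We also need three deeper results.

(I) (Gromov [17, \S3.4.3]; see [11, \S\S15.2, 16.1].) A {\it formal contact immersion} is a continuous fiberwise isomorphism of tangent bundles which preserves the orientation and the cooriented contact planes. Let $A'\subset A$ be compact polyhedra of dimension at most two in the source. Suppose that a formal contact immersion is the differential of a contact immersion near $A'$. Then it can be deformed into one with this property near $A$, by a homotopy which is supported near $A$ and is fixed near $A'$.

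(II) (Eliashberg [10].) Two tight contact structures on a closed ball which agree near the boundary are related by a contactomorphism equal to the identity near the boundary.

(III) The sphere $S^3$ is tight (Bennequin; see [14]). A closed contact manifold is tight if the complement of an embedded two-sphere is tight (Colin [4]). Contact $(-1)$-surgery preserves tightness of closed manifolds (Wand [28]).

\bigskip
\centerline{\bf 1.~Surgery of branched immersions}
\bigskip

Let $U_0\subset S^3$ be the $x$-axis together with $\infty$. A {\it standard unknot} is an image of $U_0$ under a contactomorphism of $S^3$. The circles $S^3\cap\mathbb R^2$ and $\{(e^{is},e^{-is})/\sqrt2\}$ are standard unknots.

\vskip 0.3cm
{\bf Lemma~1.} Let $U,U'$ be standard unknots. Let $\phi$ be a germ of a contactomorphism at a point of $U$ which maps $U$ into $U'$. Then $\phi$ is the germ of a contactomorphism of $S^3$ which maps $U$ onto $U'$.
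\vskip 0.3cm

{\sc Proof.} The M\"obius transformations preserving $U_0$ act transitively on it and can reverse it. So we may assume that $U=U'=U_0$, $\phi(0)=0$, and $\phi$ preserves the direction of $U_0$. The germs $\delta_{1/s}\phi\delta_s$ extend smoothly to $s=0$, with a limit $(ax+by,cy,act)$, $a,c>0$. Hence $\phi$ is joined to the identity by contact germs which fix $0$ and preserve $U_0$. The contact Hamiltonian of this isotopy vanishes on $U_0$. Multiplying it by a cutoff function gives the required contactomorphism.

\vskip 0.3cm

We say that a branched immersion $f$ {\it folds} a Legendrian knot $L$ if

1) $L$ meets $B_f$ in exactly two points, and at each of them $L$ is the $x$-axis in charts in which $f=w_2$;

2) $f$ maps both halves of $L$ bijectively onto the same embedded arc.

\vskip 0.3cm
{\bf Lemma~2.} Let $N$ be a closed ball centered at $0$. There is a branched immersion $\beta:S^3\to S^3$ of degree two which is the identity outside a smaller concentric ball and folds $U_0$ onto an arc of $U_0$. Its branch set is a circle, which lies, together with its image, in the interior of $N$.
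\vskip 0.3cm

{\sc Proof.} The mapping $W_{2,1}$ folds $S^3\cap\mathbb R^2$ onto a half of this circle. Conjugate it so that the circle is $U_0$ and $\infty$ is an interior point of the half. By Lemma~1 a local inverse at $\infty$ extends to a contactomorphism preserving $U_0$. Precompose with this contactomorphism, and conjugate by a small dilation.

\vskip 0.3cm

Conjugating by a contactomorphism of $S^3$, we can place $N$ at any point. Suppose that $f$ is a contact embedding near a ball $\widetilde N$ and $f(\widetilde N)=N$. To {\it insert a bubble} means to replace $f$ by $\beta\circ f$ on $\widetilde N$. The source is not changed. The ball $\widetilde N$ now consists of two parts. The {\it neck} is a spherical shell which covers $N$ twice; its deck involution exchanges the boundary spheres. The {\it new sheet} is the inner ball, which is mapped diffeomorphically onto $S^3\setminus N$.

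\vskip 0.3cm
{\bf Lemma~3.} For every Legendrian knot $K\subset S^3$ there are a branched immersion $g:S^3\to S^3$ and a standard unknot $U$, disjoint from $B_g$, which $g$ maps diffeomorphically onto $K$.
\vskip 0.3cm

{\sc Proof.} We may change $K$ by a Legendrian isotopy. Off the link $\{z_1z_2=0\}$ a Legendrian curve is recovered from its front on the torus $(\vartheta_1,\vartheta_2)$ by the formula $d\vartheta_2/d\vartheta_1=-r_1^2/r_2^2$. Put $K$ in grid position (see [1]). Its front then consists alternately of segments of slopes $-\varepsilon$ and $-1/\varepsilon$, joined by rounded corners or cusps. The segments lie near distinct horizontal and vertical circles, and $\varepsilon$ is arbitrarily small.

A nearly horizontal segment corresponds to an arc of $K$ whose $z_1$-projection approaches $0$ almost radially, turns about $0$ through an angle $a$, $0<|a|<2\pi$, and leaves almost radially. If $a<0$, push this arc across the circle $\{z_1=0\}$, so that $a$ becomes $a+2\pi$. The increment of $\vartheta_2$ changes by $O(\varepsilon)$, which is absorbed by the next segment. No other strand is nearby, so this is a Legendrian isotopy. In the same way we make all nearly vertical segments point downwards. After a small perturbation of the radial pieces, $\dot\vartheta_1>0$ and $\dot\vartheta_2<0$ everywhere on $K$.

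Let $2\pi k$ and $-2\pi l$ be the total increments of $\vartheta_1$ and $\vartheta_2$. The front $(\vartheta_1/k,\vartheta_2/l)$ is closed and defines a lift $U$ of $K$ under $g=W_{k,l}$. It is the graph of a decreasing diffeomorphism of the circle. Linear interpolation to the graph $\vartheta_2=-\vartheta_1$ shows that $U$ is a standard unknot.

\vskip 0.3cm
{\bf Lemma~4.} Suppose that $f:Y\to S^3$ folds $L$. The result of either contact $(\pm1)$-surgery on $L$ has a branched immersion which equals $f$ outside an arbitrarily small neighborhood of $L$, and maps the rest into an arbitrarily small neighborhood of $f(L)$.
\vskip 0.3cm

{\sc Proof.} Let $\lambda=x\,dy-y\,dx-d(\chi(x)y)$, where $\chi$ is smooth, odd and equal to $1$ near $x=1$. The form $\lambda$ is invariant under $z\mapsto-z$, and near $\pm1$ it equals $r^2d\vartheta$ in polar coordinates centered there. The segment $I=[-1,1]$ is Legendrian for $dt+\lambda$. By the neighborhood theorem, the target charts at the ends of $f(L)$ extend to a chart $P\times(-2\varepsilon,2\varepsilon)$ with this form, in which $f(L)=I$ and $P$ is a thin disc containing $I$. A neighborhood of $L$ is then $\widetilde P\times(-2\varepsilon,2\varepsilon)$, where the annulus $\widetilde P$ is the double cover of $P$ branched at $\pm1$, and $f$ is the projection. We take it inside a standard neighborhood of $L$, so that it is tight.

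For small $\eta>0$ put $H=\eta\,k(x^2+y^2/\eta^2)$, where $k'=\pm\pi$ on $[0,1+\eta]$, $k=0$ on $[1+2\eta,\infty)$, and $|k'|\leq\pi$. The contact flow of $H$ is
$$
\dot x=-k'y/\eta,\qquad\dot y=\eta k'x,\qquad\dot t=H-\lambda(\dot z)=O(\eta).
$$
Its time-one mapping has the form $\Sigma(z,t)=(\sigma(z),t+c(z))$, where $\sigma$ is a half twist and $c=O(\eta)$. Near $I$ we have $\sigma(z)=-z$, and $c$ is constant. Therefore $\Sigma$ lifts to a smooth contactomorphism $\widetilde\Sigma$ of $\widetilde P\times\mathbb R$ which covers a Dehn twist of $\widetilde P$. Cutting off $H$ in $t$, we get a compactly supported contactomorphism $\Psi$ of $P\times(-\varepsilon,\varepsilon)$ which equals $\Sigma$ near $\{t=0\}$.

Replace $\widetilde P\times(-\varepsilon,\varepsilon)$ by the union of its part $\{t\geq0\}$ and its part below $\widetilde\Sigma(\{t=0\})$, glued by $\widetilde\Sigma$. Use $\Psi\circ f$ on the first part and $f$ on the second. Since $f\circ\widetilde\Sigma=\Psi\circ f$ near $\{t=0\}$, this is a branched immersion, and it equals $f$ near the boundary.

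The annulus $\widetilde P$ gives the contact framing of $L$. So the regluing is a surgery with coefficient $\pm1$, and both signs occur. The new solid torus embeds in $\widetilde P\times(-2\varepsilon,2\varepsilon)$, by $\widetilde\Sigma$ on the first part and the identity on the second. Hence it is tight. The lemma is proved.

\vskip 0.3cm
{\bf Proposition~1.} Let $f:Y\to S^3$ be a branched immersion, and let $Y'$ be obtained by a contact $(\pm1)$-surgery on a Legendrian knot $L$ in the interior of $Y$. Then some branched immersion $Y'\to S^3$ equals $f$ near the boundary.
\vskip 0.3cm

{\sc Proof.} By general position $L$ avoids $B_f$, and $f$ embeds it onto a knot $K$. Composing with a contactomorphism of $S^3$, we may assume that $K$ coincides with $U_0$ near $0$. Take $g$ and $U$ from Lemma~3, and apply Lemma~1 to the local inverse of $g$ at $0$ which maps $K$ into $U$. After precomposition, $g$ is the identity near $0$ and maps $U_0$ diffeomorphically onto $K$.

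Let $N$ be a small ball about $0$, and let $\widetilde N$ be its preimage under $f$ near the corresponding point of $L$. Replace $f$ by $g\circ\beta\circ f$ on $\widetilde N$. The result is a branched immersion which folds $L$ onto the complement of a short arc in $K$. It remains to apply Lemma~4.

\bigskip
\centerline{\bf 2.~The extension theorem}
\bigskip

We first solve the extension problem without regard to the contact structure.

\vskip 0.3cm
{\bf Lemma~5.} Under the hypotheses of Theorem~C there is a mapping $G:Y\to S^3$, equal to $f$ near $\partial Y$, which is an orientation-preserving local diffeomorphism off finitely many disjoint interior circles. Near each circle, $G$ is a double cover of an embedded solid torus, branched along the core.
\vskip 0.3cm

{\sc Proof.} The assertion holds for the inclusion. Let $g_s$ be a homotopy of immersions of a two-sided collar of $\partial Y$, from the inclusion to $f$. For $s'$ close to $s$ we have $g_{s'}=g_s\circ\phi$ near $\partial Y$, where $\phi$ is a diffeomorphism close to the identity. Such a $\phi$ is a product of diffeomorphisms which are close to the identity and have small supports.

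So it suffices to pass from an immersion $g$ which has an extension $G$ to $g\circ\phi$, in the following situation. There is a chart $\{p\in\mathbb R^3:|p|<3\}$ on which $g$ is an embedding and $Y=\{p_3\geq0\}$, and $\phi$ has compact support in $V=\{|p|<1\}$.

Let $D=\{p_3=\varepsilon,\ p_1^2+p_2^2\leq4\}$, with $\varepsilon$ so small that $G=g$ on the part $0\leq p_3\leq2\varepsilon$ of the chart. Slit $Y$ along $D$, slit a copy of $S^3$ along $g(D)$, and glue the slits crosswise. The mappings $G$ and $\id$ combine to a mapping with one more branch circle. The double cover of $S^3$ branched along an unknot is $S^3$. Hence the new source is diffeomorphic to $Y$ relative to a neighborhood of the boundary.

The layer $V\cap\{0\leq p_3\leq\varepsilon\}$ of the old source and the part $g(V\cap\{p_3\geq\varepsilon\})$ of the added sphere together form a half ball. It is mapped diffeomorphically onto $g(V\cap Y)$. On this half ball compose the mapping with $g\phi g^{-1}$. The result extends $g\circ\phi$.

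\vskip 0.3cm

The next lemma is a relative form of the surgery theorem of Ding and Geiges [6].

\vskip 0.3cm
{\bf Lemma~6.} Let two contact structures $\xi',\xi$ on a compact connected manifold $Y$ agree near $\partial Y\neq\emptyset$. Then finitely many contact $(\pm1)$-surgeries in the interior transform $(Y,\xi')$ into $(Y,\xi)$, up to a contactomorphism equal to the identity near $\partial Y$.
\vskip 0.3cm

{\sc Proof.} One Lutz twist turns $\xi$ into an overtwisted structure $\xi_1$. The first obstruction to a homotopy of plane fields from $\xi'$ to $\xi_1$, relative to the boundary, lies in $H^2(Y,\partial Y)=H_1(Y)$. A Lutz twist of $\xi'$ along a transverse knot in a suitable class removes it. The remaining obstruction is concentrated in a ball and is removed by Lutz twists in that ball [14, \S\S4.2, 4.3]. We obtain an overtwisted structure homotopic to $\xi_1$ relative to a neighborhood of the boundary. By Eliashberg's classification in its relative form [9, Theorem~3.1.1], it is isotopic to $\xi_1$ relative to such a neighborhood.

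A Lutz twist is the result of two contact $(+1)$-surgeries near the knot [7]. A $(+1)$-surgery is undone by a $(-1)$-surgery [14, Proposition~6.4.5]. So we can pass by surgeries from $\xi'$ to $\xi_1$, and then back to $\xi$.

\vskip 0.3cm
{\sl Proof of Theorem~C.} Take $G$ from Lemma~5. The core of each solid torus is isotopic inside it to a transverse knot. Composing $G$ near each branch circle with such an isotopy, we make the images of these circles transverse.

Pull back the contact structure of $S^3$. At the branch circles use $w_2$ over standard neighborhoods of the transverse knots to define charts (cf.\ [16]). We get a contact structure $\xi'$ on $Y$, standard near $\partial Y$, and a branched immersion $(Y,\xi')\to S^3$ which equals $f$ near $\partial Y$. Lemma~6 and Proposition~1 complete the proof.

\bigskip
\centerline{\bf 3.~Mappings with prescribed height}
\bigskip

Fix $F=\{a_1,\dots,a_q\}\subset S^3$, $q\geq2$, and put $M=S^3\setminus F$. For each $i$ choose a M\"obius transformation $m_i$ with $m_i(0)=a_i$, so that the balls $B_i=m_i(\{\|p\|\leq1\})$ are disjoint. Put $\Delta_i=m_i\delta_{1/2}m_i^{-1}$.

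Let $T$ be the union of $q$ rays $\{(i,\tau):\tau\geq0\}$ with common origin $0$. It carries the path metric $d_T$, we write $|(i,\tau)|=\tau$, and its {\it vertices} are the integer points. The {\it height} $h:M\to T$ equals $0$ outside the balls $B_i$, and equals $(i,\tau)$ on $m_i(\{\|p\|=2^{-\tau}\})$. For a vertex $v=(i,k)$ put $g_v=\Delta_i^k$. For a vertex $e\neq0$ let $S_e$ be the sphere $h^{-1}(e)$.

For a $1$-Lipschitz function $\rho:\mathbb H\to(0,\infty)$ let $d_\rho$ be the path metric with horizontal length element $ds/\rho$. A {\it model} consists of such a function $\rho$, a mapping $u:\mathbb H\to T$, and a family of mappings $s$ from the vertices of $T$ to $\mathbb H$, called {\it sections}. We require that, with some constants $C,C'$,

(M1) $d_T(u(p),u(p'))\leq C(1+d_\rho(p,p'))$;

(M2) $d_T(u(s(v)),v)\leq C$, and $d_\rho(s(v),s(v'))\leq C$ for adjacent $v,v'$;

(M3) every $d_\rho$-ball of radius $C$ contains $s(v)$ for at least one and at most $C'$ pairs $(s,v)$.

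\vskip 0.3cm
{\bf Theorem~1.} For every model there is a branched immersion $f:\mathbb H\to S^3$ with bounded distortion such that $f(\mathbb H)=M$ and $d_T(h\circ f,u)$ is bounded.
\vskip 0.3cm

In this section distances in $\mathbb H$ refer to $d_\rho$. The bound for the distortion will come from using only finitely many local pieces. We explain this first.

Let $Q=[-1,1]^3$. A {\it cell} is a similarity $\sigma(p)=\delta_{2^n}(\gamma p)$, $n\in\mathbb Z$, $\gamma\in\mathbb Z^3$, such that
$$
2^n\leq\rho(\sigma(0))/100\leq2^{n+3}.
$$
We identify it with the Euclidean parallelepiped $\sigma(Q)$. The interiors of the cells cover $\mathbb H$. The cells have diameter less than $1$, and a ball of radius $R$ meets at most $C(R)$ of them. For cells at distance at most $R$ there are only finitely many possible mappings $\sigma^{-1}\sigma'$. To each cell we attach a vertex $v(\sigma)$ nearest to $u(\sigma(0))$.

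Consider data such as labels of cells, subsets of $\mathbb H$, and mappings of these subsets into $S^3$. To {\it normalize them at} $\sigma$, we restrict them to the cells joined to $\sigma$ by at most $R$ successively intersecting cells, and transport them by $\sigma^{-1}$ in the source and by $g_{v(\sigma)}^{-1}$ in the target. The data have {\it finite type} if for each $R$ only finitely many results occur. Since $\Delta_i$ shifts $h$ by one on $B_i$, the part of $M$ with heights at bounded distance from $v(\sigma)$ also has only finitely many normalized forms.

Each geometric construction below consists of operations attached to cells, boundedly many to a cell. Each operation uses and changes the data only within a bounded distance. Color the operations with finitely many colors, so that operations of one color are far apart. Perform them color by color, and make the same choice whenever the normalized data are the same. This preserves finite type. We follow this rule without further mention. Combinatorial choices, such as a pairing of objects at bounded distance, are recorded by labels from a finite set.

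\vskip 0.3cm
{\sc Proof.} {\sl Step 1. An immersion near the faces.} Take a partition of unity of finite type subordinate to the cells. With these weights let $u_0(p)\in T$ be the barycenter of the vertices $v(\sigma)$, and let $\rho_0(p)$ be the mean of the scales $2^n$. Fix a continuous mapping $\Theta:T\to M$ such that $h(\Theta(i,\tau))=(i,\tau)$ and $\Theta(i,\tau+1)=\Delta_i\Theta(i,\tau)$ for $\tau\geq1$.

The contact plane bundle of $S^3$ is trivial. So $M$ has a frame adapted to the contact structure which on $B_i\setminus\{a_i\}$ is the image of $(\|p\|X_1,\|p\|X_2,\|p\|^2\partial_t)$ under $m_i$. Send the frame $(\rho_0X_1,\rho_0X_2,\rho_0^2\partial_t)$ at $p$ to this frame at $\Theta(u_0(p))$. We get a formal contact immersion $\mathbb H\to M$ of finite type.

Apply (I) to the boundary of each cell, relative to the faces already treated. As the target use an open part of $M$ with heights at bounded distance from $v(\sigma)$. We obtain a formal contact immersion whose base mapping $f_1:\mathbb H\to M$ is a contact immersion near the union $\mathcal S$ of all faces. Moreover, $d_T(h\circ f_1,u)$ is bounded.

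\vskip 0.2cm
{\sl Step 2. Filling.} Each component of $\mathbb H\setminus\mathcal S$ lies in a cell. Choose in it a compact connected smooth domain $Y$, so large that the formal immersion is the differential of $f_1$ near the complement of the interiors of all these domains. Attach $Y$ to a cell $\sigma$ containing it, and put $v(Y)=v(\sigma)$.

Since $\mathbb H$ is contractible, our bundle mapping $T\mathbb H\to TS^3$ is homotopic to the differential of the inclusion. By the Smale--Hirsch theorem [11], $f_1$ is regularly homotopic to the inclusion near $\partial Y$. Applying Theorem~C in each $Y$, we obtain a branched immersion $f_2:\mathbb H\to S^3$ of finite type.

The closure $F^*$ of $\bigcup_vg_v^{-1}(F)$ consists of finitely many convergent sequences and their limits. We choose the fillings so that
\begin{equation}
g_{v(Y)}^{-1}f_2(B_{f_2}\cap Y)\cap F^*=\emptyset.
\end{equation}
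This is possible by general position, since near a branch point one may insert a small compactly supported contactomorphism between $w_k$ and the target chart. We first avoid the limit points, and then the finitely many points which remain nearby.

For vertices $e\neq0$ and $v\neq e$, let $D(e,v)$ be the closed ball in $S^3$ bounded by $S_e$ which does not contain $h^{-1}(v)$. The set $g_v^{-1}D(e,v)$ meets $F^*$, and its spherical diameter tends to zero uniformly as $d_T(e,v)\to\infty$. By (1) and finite type there is an integer $\ell$ with the following property. If $d_T(e,v(Y))\geq\ell$, then $D(e,v(Y))$ meets neither $f_1(Y)$ nor $f_2(B_{f_2}\cap Y)$.

The preimage of such a ball in $Y$ then consists of disjoint balls mapped diffeomorphically. Their number $n_Y$ does not depend on $e$: it is the degree of the mapping of the double of $Y$ formed by $f_2$ and $f_1$. The numbers $n_Y$ are bounded. We also take $\ell$ large compared with the constants of the model and of Step~1.

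\vskip 0.2cm
{\sl Step 3. Removing the preimages of $F$.} For an even integer $P$ consider two {\it cuttings} of $T$ of period $P$. One is at the vertices $e$ with $|e|=P,2P,\dots$, and the other at those with $|e|=P/2,3P/2,\dots$. The closed pieces are called {\it blocks}. The middle of the block containing $0$ is understood to be $0$. Every vertex is at distance at least $P/4$ from all cuts of one of the two cuttings.

A {\it plug} for a block $b$ is a family of disjoint closed balls in $\mathbb H$, one for each endpoint $e$ of $b$. The ball for $e$ is required to be mapped diffeomorphically onto the side of $S_e$ opposite to $h^{-1}(b)$.

Put $P=4\ell$. For each $Y$ choose a block $b(Y)\ni v(Y)$ of period $P$ whose endpoints are at distance at least $\ell$ from $v(Y)$. Group the corresponding balls of Step~2 into $n_Y$ plugs for $b(Y)$. These plugs contain $f_2^{-1}(F)$. Outside them,
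\begin{equation}
d_T(h\circ f_2,u)\leq C_1.
\end{equation}

By (M1)--(M3) we can assign to each $Y$ a section $s$ with $s(v(Y))$ at bounded distance from $Y$. Then each pair (section, block) receives at most $n$ plugs, for some $n$. Let $P'$ be a large even integer, to be fixed in Step~4. For every section $s$ we form the following {\it chains}. A chain is a copy of a cutting, with one place for a plug in each block.

a) There are $n$ ordinary chains for each of the two cuttings of period $P$.

b) There is one reserve chain, of period $P$.

c) There are two long chains, one for each cutting of period $P'$.

\noindent Chains of the kinds a) and b) are called short. Distribute the plugs assigned to $s$ among the places of its ordinary chains.

Every empty place, in a chain of any kind, is filled by inserting a bubble. If $v$ is the middle of its block $b$, we insert the bubble at a point $p$ near $\mathcal S$ and outside all $Y$, within distance $2$ of $s(v)$. Then $h(f_2(p))$ is interior to $b$, so the new sheet contains a plug for $b$. Outside this plug the heights on the bubble belong to $b$. By (M3) each cell receives boundedly many bubbles.

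The bubbles are chosen small and in general position, as follows. Let $R$ exceed all the distances occurring in Step~4; it depends on $P'$, but not on the sizes of the bubbles. Choose $p$ so that $f_2(p)$ lies on no sphere $S_e$ and is not the image of a branch point within distance $2R$ of $p$. Require also that chosen points within distance $2R$ of each other have distinct images. Take the balls $N$ about these images so small that they have the same properties. Take them also so small that the components of $f_2^{-1}(N)$ within distance $R$ of $p$ are balls of diameter less than $1$.

Now remove the interiors of all plug balls. At each cut $e$ of each chain, the two adjacent plugs contain balls which are mapped onto the two sides of $S_e$. Glue their boundaries by identifying points with equal images. We call the resulting sphere a {\it joint}, short or long according to its chain. We obtain a contact manifold $X$ and a branched immersion
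$$
f_3:X\to M,
$$
with $d_T(h\circ f_3,u)$ bounded. The manifold $X$ is $\mathbb H$ with one handle for each joint.

\vskip 0.2cm
{\sl Step 4. A folded knot through each joint.} We construct disjoint Legendrian knots $L_J\subset X$ of bounded diameter, one for each joint $J$, such that

1) $f_3$ folds $L_J$, and $L_J$ crosses $J$ once, transversally;

2) if $J$ is short, $L_J$ meets no other joint;

3) if $J$ is long, $L_J$ meets no other long joint.

Let $J$ be a short joint, at a cut $e$ of a chain of the section $s$. One of the long chains of $s$ has a block $b'\ni e$ whose endpoints are at distance at least $P'/4$ from $e$. Call the bubble of this block the carrier, and let $N$ be its target ball.

Draw an arc $\gamma$ as follows. It starts on the branch circle of the carrier and leaves the neck through the outer boundary. It follows the section to $s(e)$ and goes to one of the two plug balls of $J$, through a neck if this ball lies in a bubble. It crosses $J$, and returns in the same way to another point of the branch circle.

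Between its two passages through the neck of the carrier, we make $\gamma$ avoid $f_3^{-1}(N)$. We also make it avoid all other joints and bubbles. By the choices in Step~3 the obstacles are disjoint balls of diameter less than $1$, so this costs only bounded detours. By (2) and (M2), the heights along $\gamma$ stay within a distance $C_2$ of the segment from $e$ to the middle of $b'$, where $C_2$ does not depend on $P'$. Fix $P'>\max(4C_2,P)$. Then these heights are interior to $b'$.

By approximation and general position we can make $\gamma$ Legendrian, with interior disjoint from the branch set, and with $f_3\circ\gamma$ embedded. We keep the single crossing of $J$, and let $\gamma$ run along the $x$-axis of a winding chart at both ends. The arc $f_3\circ\gamma$ has a second lift $\gamma^*$ with the same endpoints. In the neck of the carrier it is given by the deck involution, and elsewhere it lies in the new sheet of the carrier. It meets no joint, because its heights are interior to $b'$. Put $L_J=\gamma\cup\gamma^*$.

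Now let $J$ be long. Use as the carrier a bubble of the reserve chain of $s$ whose block contains $e$. The new sheets of the reserve chain, glued along its joints, are mapped diffeomorphically onto $M$ minus the target balls of its bubbles. Draw $\gamma$ as before, avoiding the preimages of all these balls outside the neck of the carrier. Only boundedly many of them lie at the relevant heights. The second lift $\gamma^*$ exists in the reserve chain, and so it crosses only short joints. Finally, general position makes all the knots disjoint.

\vskip 0.2cm
{\sl Step 5. Cancelling the handles.} For each short joint perform the contact $(-1)$-surgery on $L_J$, close to this knot. By Lemma~4 the new manifold has a branched immersion which still takes values in $M$.

Choose disjoint regular neighborhoods of the sets $J\cup L_J$ for short $J$, which contain the surgeries and avoid the long joints. Each of them comes from a ball $G_J\subset\mathbb H$, namely a neighborhood of two plug balls and of an arc between them. Let $G_J'$ be the result of gluing $J$ and performing the surgery in $G_J$.

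Since $L_J$ crosses $J$ exactly once, the surgery cancels the handle, and $G_J'$ is a ball. It is tight: perform the same two operations on $S^3\supset G_J$ and apply (III). By (II), the identity near the boundary extends to a contactomorphism $G_J'\to G_J$.

With these identifications the source becomes $\mathbb H$ with only the long joints. The transported knots $L_J$ of the long joints are disjoint and folded. Each crosses its own joint once and meets no other joint. We repeat the argument for them. The result is a branched immersion $f:\mathbb H\to M$ of finite type. Both rounds of changes took place in disjoint sets of bounded diameter, so $d_T(h\circ f,u)$ is bounded.

\vskip 0.2cm
{\sl Step 6. Conclusion.} Near each cell we have $f=g_{v(\sigma)}\circ\varphi\circ\sigma^{-1}$, where $\varphi$ is one of finitely many branched immersions defined near $Q$. Since $g_{v(\sigma)}$ and $\sigma$ are conformal, the distortion of $f$ is bounded.

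The image of $f$ is open. It is also the union of a family of compact sets $g_v\varphi(Q)$, only finitely many of which meet a given compact subset of $M$. Hence it is closed in $M$, and $f(\mathbb H)=M$. Theorem~1 is proved.

\vskip 0.3cm
{\sl Proof of Theorem~B.} Take $F=\{0,\infty\}$, $B_1=\{\|p\|\leq1/2\}$ and $B_2=\{\|p\|\geq2\}\cup\{\infty\}$. Then $T=\mathbb R$ and $h(p)=\log_2\|p\|+O(1)$. The functions $\rho=1$, $u=x$ and the sections $k\mapsto(0,y,t)(k,0,0)$, $y,t\in\mathbb Z$, form a model. Apply Theorem~1.

\bigskip
\centerline{\bf 4.~Domains with a common boundary}
\bigskip

It remains to construct a model for every $q$. The preimages of the open rays of $T$ will be $q$ open sets, the lakes, with a common boundary. We obtain them by growing thin fingers at smaller and smaller scales.

Objects {\it at scale $r$} are measured after the dilation $\delta_{1/r}$, in a fixed left-invariant Riemannian metric. A {\it motion} is a rotation about the vertical axis followed by a left translation. A {\it marked half-space} is the image of the pair $(\{x<0\},0)$ under a motion.

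An {\it $A$-configuration at scale $r$} is a union $\Omega=\Omega^1\cup\dots\cup\Omega^q$ of nonempty open sets with disjoint closures, with boundaries $S^i=\partial\Omega^i$ and $S=\partial\Omega$, such that

(C1) for each $p\in S$ there is a motion $\kappa$, $\kappa(0)=p$, for which $\delta_{1/r}\kappa^{-1}\Omega$ coincides in $[-1/A,1/A]^3$ with $\{x<g(y,t)\}$, where $g(0)=g_y(0)=0$ and $\|g\|_{W^4_\infty}\leq A$;

(C2) each point outside $\Omega$ is joined to each $S^i$ by a path outside $\Omega$ of diameter at most $Ar$.

\noindent We call $i$ the color. A periodic arrangement of thin vertical cylinders of $q$ colors is a configuration at scale $1$.

Let $\Omega$ be an $A$-configuration at scale $1$. By (C1) and a partition of unity there is a smooth unit horizontal field $V$ near $S$ which is close to the outer horizontal normal. Its derivatives are bounded in terms of $A$. Its flow gives coordinates $(\zeta,s)\in S\times[0,2\varepsilon]$ on an outer collar, where $\varepsilon=\varepsilon(A)$.

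\vskip 0.3cm
{\bf Lemma~7.} Let $A$ be large in terms of $q$. There is $C_0$ such that the following holds for all sufficiently large $b$. For every $A$-configuration $\Omega$ at scale $1$ there are a function $e:S\to[3\varepsilon/4,5\varepsilon/4]$ and a contactomorphism $\Phi$ of $\mathbb H$, equal to the identity on $\Omega\cup\{s\leq\varepsilon/2\}$, such that
$$
\widetilde\Omega=\Phi\bigl(\Omega\cup\{s<e(\zeta)\}\bigr)
$$
is an $A$-configuration at scale $1/b$. The bijection $\pi:\widetilde S\to S$, defined by $\pi(\Phi(\zeta,e(\zeta)))=\zeta$, satisfies
\begin{equation}
d(p,\pi(p))\leq C_0.
\end{equation}
For $\zeta\in S^i$ the point $\zeta'=(\zeta,\varepsilon)$ lies within distance $C_0/b$ of $\widetilde S$, and
\begin{equation}
d(\pi(p),\zeta)\leq C_0\bigl(d(p,\zeta')+1/b\bigr)^{1/2}\quad\text{for }p\in\widetilde S^i\cap B(\zeta',1).
\end{equation}
The derivatives of $\Phi^{\pm1}$, and those of $e$ up to order four, have bounds independent of $\Omega$. These bounds depend on $b$, but $C_0$ does not.
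\vskip 0.3cm

{\sc Proof.} We first prepare a system of tubes which depends only on $q$.

{\sl The finger.} Use the contact form $dt-y\,dx$, and put $D=[-1,1]^2$, $D'=[-\frac12,\frac12]^2$ in the $(y,t)$-plane. Take a Hamiltonian $H=-\varphi(y)\chi(x,t)$ with compact support in the interior of $[-1,5]\times D$. Let $0\leq\chi\leq1$, $\varphi'\leq1$, and $H=-y$ near $[-\frac12,\frac92]\times D'$. Its flow has $\dot x=-H_y\leq1$, and it is the unit translation flow in $x$ where $H=-y$. So its time-four mapping $\psi$ is a translation on $[-\frac12,\frac12]\times D'$. Hence the finger $\psi(\{x<0\})$ lies in $\{x<4\}$, and coincides with this set in the box $[\frac72,\frac92]\times D'$.

{\sl The arcs.} Choose $q$ contact embeddings of $[2,5]\times[-3,3]^2$ into $B(0,1)$ whose lattice translates are all disjoint. Thus each lattice point has a {\it station} of each color. Two lattice points are neighbors if they differ on the right by $(\pm1,0,0)$ or $(0,\pm1,0)$.

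For each color and each ordered pair of neighbors choose a Legendrian {\it edge arc}, equivariantly under the lattice. It begins in the first station as $[\frac{15}4,5]\times\{(0,t_0)\}$, where $0<|t_0|<\frac12$ and different arcs from this station have different $t_0$. It ends in the second station as $[2,5]\times\{(0,0)\}$. Otherwise it avoids the stations. Fix a large number $R$, much larger than the diameters of these arcs.

The marked half-spaces form a compact set modulo the lattice. Choose a lattice-invariant family, finite modulo the lattice, which approximates each of them closely on the ball of radius $20R$ about the marked point. For each member and each color choose equivariantly a Legendrian {\it root arc}, of diameter at most $10R$. It begins as the segment $[-1,1]$ of the $x$-axis of the half-space, and afterwards stays in $\{x\geq1\}$. It ends as above in the station of a lattice point with $3R\leq x\leq4R$, and otherwise avoids the stations. To make the last requirement possible, we take the stations small and close to the lattice points, and use only half-spaces whose initial segment avoids them. Every half-space has such a marking within a bounded distance of any given one.

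By general position, arcs with different final stations are disjoint.

{\sl The tubes.} By the neighborhood theorem each arc is the core $[-1,5]\times\{(0,0)\}$ of a contact chart which is the station chart for $x\geq2$. For an edge arc we take this chart to be $(4+x/4,4y,t_0+t)$ for $x\leq1$, in the coordinates of the first station. For a root arc we let it preserve the coordinate $x$ of the half-space for $x\leq1$. Precompose the chart with the contact mapping
$$
(x,y,t)\mapsto(x,\ k(x)y+k'(x)t,\ k(x)t),
$$
where $k$ is a very small positive constant for $x\leq2$, $k=1$ for $x\geq3$, and $0\leq k'\leq2$. This gives a {\it tube}, that is, a contact embedding of $[-1,5]\times D$.

Tubes with different final stations are disjoint, with one exception. A tube leaving a station meets a tube entering it in a thin straight rod contained in $[\frac{15}4,5]\times D'$. Consequently, the finger in the entering tube meets the leaving tube exactly in its part $\{x<0\}$.

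{\sl The construction.} Put $\Omega'=\Omega\cup\{s<\varepsilon\}$ and dilate by $b$. The function $g$ in a graph representation becomes $b\,g(y/b,t/b^2)$. So, as $b\to\infty$, the set $\Omega'$ is uniformly $W^4_\infty$-close to a half-space on balls of any fixed radius about its boundary points.

Choose marked points close to $\partial\Omega'$ which are $100R$-separated and are $300R$-dense in $\partial\Omega'$, each with an approximating half-space from our family. By a small perturbation, make $\Omega'$ coincide with this half-space within distance $2$ of the marked point. The new boundary is still transverse to $V$. So the new set has the form $\Omega''=\Omega\cup\{s<e(\zeta)\}$. At each marked point take the root tube of the color of the boundary there. Its final lattice point is called a root of this color.

Consider the graph of lattice points at distance at least $R$ from $\Omega'$. Each vertex $\gamma$ is joined in this graph to a root of color $i$ by a path of length at most
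\begin{equation}
C(A)\bigl(1+\dist(\gamma,\Omega'^{\,i})\bigr).
\end{equation}
Indeed, near the almost flat boundary one of the four generators moves $\gamma$ away from it, so we can first reach distance $3R$. If $\gamma$ is within distance $c(A)b$ of $\Omega'^{\,i}$, we then follow a shortest horizontal curve towards this set. Otherwise (C1) and (C2) give a horizontal curve to it, outside $\Omega'$, of length at most $C(A)b$. We keep the curve at distance at least $2R$ from $\Omega'$, and finish it along the boundary at a nearby root. Since $R$ is large, a path in the graph follows this curve.

For each color $i$, give each vertex other than a root of color $i$ a parent: a neighbor which is nearer in the graph to these roots. We obtain a forest of finite trees, of depth at most $C(A)b$. Apply $\psi$ first in the root tubes, and then in the tubes from parents to children, in the order of depth. Let $\Phi$ be the composition. It has the stated bounds, since different trees have disjoint supports. When the turn of a tube comes, the current set meets it exactly in $\{x<0\}$. Hence $\Phi(\Omega'')$ is $\Omega''$ with the standard finger put into each tube used.

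{\sl Verification.} Near each boundary point, $\Phi(\Omega'')$ is either almost a half-space or one of finitely many smooth models, up to a lattice translation. This gives (C1) with a constant depending only on $q$.

Each point outside $\Phi(\Omega'')$ is within a distance depending only on $q$ of a vertex, and all $q$ stations of that vertex contain fingers. The tubes used form a regular neighborhood of a forest attached to $\partial\Omega''$ at its roots, with finitely many local shapes. So paths can be led around them with bounded detours. In a tube, the complement $\psi(\{x\geq0\})$ of the finger is connected and contains $[4,5]\times D$, from which the next tubes take only thin parallel rods. Thus every point outside the fingers can leave the tubes, and every finger can be reached through the end of its tube. This gives (C2), again with a constant depending only on $q$. We take $A$ larger than these constants.

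Finally, if $p\in\widetilde S$ lies outside the tubes, then $\Phi^{-1}(p)=p$. Otherwise $\Phi^{-1}(p)$ lies in the root tube of the same tree. In the original scale, (5) therefore gives
$$
d(p,\Phi^{-1}(p))\leq C(A)\bigl(\dist(p,\Omega'^{\,i})+1/b\bigr),\qquad p\in\widetilde S^i.
$$
The projection along $V$ is Lipschitz in the Riemannian metric, hence $\frac12$-H\"older in $d$. This proves (3) and (4). The assertion about the distance from $\zeta'$ to $\widetilde S$ is clear from the construction. The lemma is proved.

\bigskip
\centerline{\bf 5.~Omitted sets}
\bigskip

{\bf Theorem~2.} For every $q\geq2$ there exists a model.
\vskip 0.3cm

{\sc Proof.} {\sl Step 1. The lakes.} Start from the cylinders and iterate Lemma~7, with a large $b$ to be fixed below. We get configurations $\Omega_j$ at the scales $r_j=b^{-j}$, $j\geq0$. Since $\mathbb H$ is connected, some point lies outside all of them. Move it to $0$, dilate by $b^n$, shift the index by $n$, and let $n\to\infty$.

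All objects have uniform bounds at their own scale. A diagonal subsequence therefore gives increasing sets $\Omega_j$, $j\in\mathbb Z$, with boundaries $S_j$. They satisfy (C1), and consecutive sets are related as in Lemma~7. From (C2) we keep only this: each point outside $\Omega_j$ is within distance $Ar_j$ of each $S_j^i$.

The lake of color $i$ is $\bigcup_j\Omega_j^i$. Let $Z\ni0$ be the complement of the lakes, and put $r(p)=\dist(p,Z)$. The collars give $r\geq cr_j$ on $\Omega_j$. Outside $\Omega_j$ we have $r\leq Ar_j$, because a ball which meets two lakes meets $Z$. Thus $\mathbb H\setminus Z$ is the union of the {\it layers} $\Omega_{j+1}\setminus\Omega_j$, and $cr_{j+1}\leq r\leq Ar_j$ in the $j$-th layer.

Every lake accumulates at every point of $Z$. Its components are unbounded, since one can go up through the layers indefinitely. Spheres in $\mathbb H$ are connected, so every sphere centered on $Z$ meets $Z$.

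By [20,\,27], $Z$ carries a doubling measure $\mu$ whose constant depends only on the doubling constant of $\mathbb H$. The property of spheres implies reverse doubling:
\begin{equation}
\mu(B(z,\tau))\leq(1-c)\,\mu(B(z,4\tau)),\qquad z\in Z,\ \tau>0.
\end{equation}
These constants do not depend on $b$.

\vskip 0.2cm
{\sl Step 2. The mapping $u$.} Fix a smooth function $\varphi\geq0$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Put
$$
U_j(p)=\biggl(\int\varphi\bigl(\delta_{1/(2Ar_j)}(z^{-1}p)\bigr)\,d\mu(z)\biggr)^{1/3}.
$$
On $S_j$ the gradient of $\log U_j$ at scale $r_j$ is bounded independently of $b$. By (3) and (6), for large $b$ we have $U_{j+1}(p)\leq U_j(\pi(p))/4$ on $S_{j+1}$.

Write the $j$-th layer, at scale $r_j$, as $\{\Phi(\zeta,s):0\leq s<e(\zeta)\}$. Define $U=(1-s/\varepsilon)U_j(\zeta)$ for $s\leq\varepsilon/2$. For larger $s$ interpolate linearly in $s$ to the value of $U_{j+1}$ at $s=e(\zeta)$. Let $u=(i,U)$ on the lake of color $i$, and $u=0$ on $Z$. This mapping is continuous, and off $Z$
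\begin{equation}
U(p)^3\asymp\mu\bigl(B(p,2r(p))\bigr),\qquad|\nabla_HU|\leq CU/r.
\end{equation}
Here and below $\asymp$ allows constants depending on $b$.

\vskip 0.2cm
{\sl Step 3. Ascending curves.} Fix a color. In each layer the curves $s\mapsto\Phi(\zeta,s)$ are horizontal, and $U$ increases along them as $s$ decreases. We perturb them at random, to spread them evenly.

Let $V^\perp$ be the horizontal unit field perpendicular to $V$. Take small constants $\eta'<\varepsilon/6$ and $\eta$. For $a\in[-\eta,\eta]^2$, follow $-V+a_1V^\perp$ where $2\eta'\leq s\leq3\eta'$, follow $-V+a_2V^\perp$ where $\eta'\leq s\leq2\eta'$, and follow the unperturbed curves elsewhere. For small $\eta$, the function $\log U$ still increases at a rate $\asymp1$ at scale $r_j$.

Let $\pi_a(p)\in S_j$ be the end of the curve starting at $p\in S_{j+1}$, so that $\pi_0=\pi$. The two derivatives of $\pi_a(p)$ at $a=0$ are the integrals, over two consecutive intervals, of $V^\perp$ projected to $S_j$ along the flow of $V$. The direction of this projection turns with speed bounded away from zero, because $[V,V^\perp]$ is uniformly transverse to the contact planes. For small $\eta'$ the two derivatives are therefore uniformly independent.

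Fix such an $\eta'$, and then a small $\eta$. If $a$ is uniformly distributed, the law of $\pi_a(p)$ has a bounded density with respect to the area on $S_j$ at scale $r_j$. This density is at least $c$ within distance $cr_j$ of $\pi(p)$. All constants in this paragraph are independent of $b$.

For a large integer $n$, move $\mu$ to $S_n^i$ by a Borel mapping which displaces points by at most $2Ar_n$. Let this measure travel up through the layers, with an independent parameter $a$ in each layer. Denote by $\nu_j$ the resulting measure on $S_j^i$. We claim that for $j<n$ its density is $\asymp U_j^3$.

By (3), the mass starting at $z\in Z$ reaches $S_j^i$ within distance $Cr_j$ of $z$, with $C$ independent of $b$. This gives the upper bound. For the lower bound let $\zeta\in S_j^i$. The point $\zeta'$ of Lemma~7 is within distance $Cr_{j+1}$ of some $z\in Z$. All the mass of $B(z,r_{j+1})$ reaches $S^i_{j+1}$ within distance $Cr_{j+1}$ of $\zeta'$. By (4), $\pi$ takes it into $B(\zeta,Cb^{-1/2}r_j)$. We now fix $b$ so large that, in addition, $Cb^{-1/2}<c$. Then the density at $\zeta$ is at least $c\mu(B(z,r_{j+1}))\asymp U_j(\zeta)^3$, as claimed.

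A weak limit as $n\to\infty$ gives measures $\nu_j$, $j\in\mathbb Z$, with the same bounds, which the random curves carry into one another. They define a measure $\nu$ on horizontal curves $\gamma$ in the lake, parametrized so that $U(\gamma(\tau))=\tau$, $0<\tau<\infty$. For each fixed $a$ the curves give a locally bi-Lipschitz parametrization of a layer, with uniform constants at its scale. Hence
\begin{equation}
|\dot\gamma|\asymp r/U,\qquad
\int\bigl|\{\tau:\gamma(\tau)\in G\}\bigr|\,d\nu(\gamma)\asymp\int\limits_G(U/r)^4\,dp
\end{equation}
for all Borel subsets $G$ of the lake.

\vskip 0.2cm
{\sl Step 4. The function $\rho$.} Put $U=0$ on $Z$ and
$$
\rho(p)=\inf\{d(p,p')+r(p')/U(p'):\ U(p')\geq1\}.
$$
This function is $1$-Lipschitz. By (7), $r/U$ changes by a bounded factor on $B(p,r(p)/2)$. So $\rho\asymp r/U$ on $\{U\geq1\}$.

Let $U(p)\leq2$, and let $z\in Z$ be nearest to $p$. Choose $\tau$ with $\mu(B(z,\tau))\asymp1$. By (6) and (7), $r(p)\leq C\tau$. Each lake contains points $p'$ with $d(p',z)\asymp r(p')$ at every scale. So, for a large fixed $K$, the ball $B(z,K\tau)$ contains $p$ and a point of each lake with $U\geq2$. On any fixed multiple of this ball, $U$ is bounded, and by (6) and (7) the inequality $U\geq1$ implies $r\geq c\tau$. Hence $\rho\asymp\tau$ on any such multiple. In particular $\rho>0$, and

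$(*)$ each point with $U\leq2$ is at bounded $d_\rho$-distance from a point of each lake with $U\geq2$.

In both cases $u$ has bounded oscillation on $B(p,c\rho(p))$. This is (M1).

\vskip 0.2cm
{\sl Step 5. The sections.} Choose a maximal $1$-separated set in $(\mathbb H,d_\rho)$, and let $[p]$ be a nearest point of it to $p$, chosen measurably. For a fixed lake consider the directed graph with nodes $(p,k)$, where $p$ is a point of this set and $k=1,2,\dots$. Give the edge $(p,k)\to(p',k+1)$ the weight
$$
\Lambda\,\nu\{\gamma:\ [\gamma(k)]=p,\ [\gamma(k+1)]=p'\},
$$
where $\Lambda$ is a constant. These weights form a flow, which is conserved at the nodes with $k\geq2$.

By (8) and Step~4 the curves are uniformly $d_\rho$-Lipschitz for $\tau\geq1$. So edges of positive weight have bounded length, and at their nodes $u(p)$ is at bounded distance from $(i,k)$. Again by (8), the total weight over any unit ball is bounded. If $\Lambda$ is large, then within a bounded distance of each point of the lake with $U\geq2$ there is an edge of weight at least $1$.

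Round each weight up or down to an integer, preserving the conservation law. This is possible by the integral flow theorem on finite subgraphs and a compactness argument. The integer flow splits into {\it rays} $(p_k)_{k\geq1}$. Each unit ball contains boundedly many of their points, and they pass within a bounded distance of every point of the lake with $U\geq2$.

By $(*)$, a ray of every other lake passes near the first point of a given ray. It does so with a bounded index $k$, and so it also starts nearby. Complete each ray to a section by choosing such rays in the other lakes, and let $s(0)$ be its first point. Each ray is used boundedly many times. Conditions (M2) and (M3) follow, with $(*)$ covering the set $\{U\leq2\}$. Theorem~2 is proved.

\vskip 0.3cm
{\sl Proof of Theorem~A.} If $E$ is empty, take the identity. Otherwise put $F=E\cup\{\infty\}$, so that $M=\mathbb H\setminus E$. Theorems~1 and~2 give a branched immersion of $\mathbb H$ onto $M$ with bounded distortion. It is open, discrete and locally Lipschitz, and hence belongs to $W^1_{4,\loc}$. Theorem~A is proved.

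\vskip 0.5cm
\centerline{REFERENCES}

\begin{enumerate}

\item Baker K.~L., Grigsby J.~E. {\it Grid diagrams and Legendrian lens space links}// J. Symplectic Geom. -- 2009. -- V.~7. -- P.~415--448.

\item Balogh Z.~M., F\"assler K., Peltonen K. {\it Uniformly quasiregular maps on the compactified Heisenberg group}// J. Geom. Anal. -- 2012. -- V.~22. -- P.~633--665.

\item Berstein I., Edmonds A.~L. {\it On the construction of branched coverings of low-dimensional manifolds}// Trans. Amer. Math. Soc. -- 1979. -- V.~247. -- P.~87--124.

\item Colin V. {\it Chirurgies d'indice un et isotopies de sph\`eres dans les vari\'et\'es de contact tendues}// C. R. Acad. Sci. Paris S\'er. I. -- 1997. -- V.~324. -- P.~659--663.

\item Dairbekov N.~S. {\it Mappings with bounded distortion on Heisenberg groups}// Siberian Math. J. -- 2000. -- V.~41. -- P.~465--486.

\item Ding F., Geiges H. {\it A Legendrian surgery presentation of contact 3-manifolds}// Math. Proc. Cambridge Philos. Soc. -- 2004. -- V.~136. -- P.~583--598.

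\item Ding F., Geiges H., Stipsicz A.~I. {\it Lutz twist and contact surgery}// Asian J. Math. -- 2005. -- V.~9. -- P.~57--64.

\item Drasin D., Pankka P. {\it Sharpness of Rickman's Picard theorem in all dimensions}// Acta Math. -- 2015. -- V.~214. -- P.~209--306.

\item Eliashberg Y. {\it Classification of overtwisted contact structures on 3-manifolds}// Invent. Math. -- 1989. -- V.~98. -- P.~623--637.

\item Eliashberg Y. {\it Contact 3-manifolds twenty years since J.~Martinet's work}// Ann. Inst. Fourier. -- 1992. -- V.~42. -- P.~165--192.

\item Eliashberg Y., Mishachev N. {\it Introduction to the $h$-principle} -- Providence: Amer. Math. Soc. 2002.

\item F\"assler K., Lukyanenko A., Peltonen K. {\it Quasiregular mappings on sub-Riemannian manifolds}// J. Geom. Anal. -- 2016. -- V.~26. -- P.~1754--1794.

\item F\"assler K., Lukyanenko A., Tyson J.~T. {\it Heisenberg quasiregular ellipticity}// Rev. Mat. Iberoam. -- 2019. -- V.~35. -- P.~471--520.

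\item Geiges H. {\it An introduction to contact topology} -- Cambridge: Cambridge Univ. Press. 2008.

\item Giroux E. {\it G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}// Proc. ICM (Beijing, 2002). -- V.~II. -- P.~405--414.

\item Gonzalo J. {\it Branched covers and contact structures}// Proc. Amer. Math. Soc. -- 1987. -- V.~101. -- P.~347--352.

\item Gromov M. {\it Partial differential relations} -- Berlin: Springer-Verlag. 1986.

\item Harvey S., Kawamuro K., Plamenevskaya O. {\it On transverse knots and branched covers}// Int. Math. Res. Not. -- 2009. -- N.~3. -- P.~512--546.

\item Heinonen J., Holopainen I. {\it Quasiregular maps on Carnot groups}// J. Geom. Anal. -- 1997. -- V.~7. -- P.~109--148.

\item Luukkainen J., Saksman E. {\it Every complete doubling metric space carries a doubling measure}// Proc. Amer. Math. Soc. -- 1998. -- V.~126. -- P.~531--534.

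\item Markina I.~G., Vodop'yanov S.~K. {\it On value distribution for quasimeromorphic mappings on $\mathbb H$-type Carnot groups}// Bull. Sci. Math. -- 2006. -- V.~130. -- P.~467--523.

\item Montesinos J.~M. {\it Surgery on links and double branched covers of $S^3$}// Ann. of Math. Studies. -- 1975. -- V.~84. -- P.~227--259.

\item Pankka P., Wu J.-M. {\it Deformation and quasiregular extension of cubical Alexander maps}// Preprint. -- 2019.

\item Rickman S. {\it On the number of omitted values of entire quasiregular mappings}// J. Analyse Math. -- 1980. -- V.~37. -- P.~100--117.

\item Rickman S. {\it The analogue of Picard's theorem for quasiregular mappings in dimension three}// Acta Math. -- 1985. -- V.~154. -- P.~195--242.

\item Ukhlov A., Vodopyanov S.~K. {\it Mappings with bounded $(P,Q)$-distortion on Carnot groups}// arXiv:0709.0391.

\item Vol'berg A.~L., Konyagin S.~V. {\it On measures with the doubling condition}// Math. USSR-Izv. -- 1988. -- V.~30. -- P.~629--638.

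\item Wand A. {\it Tightness is preserved by Legendrian surgery}// Ann. of Math. -- 2015. -- V.~182. -- P.~723--738.

\item Zorich V.~A. {\it A theorem of M.~A.~Lavrent'ev on quasiconformal space maps}// Mat. Sb. -- 1967. -- V.~74. -- P.~417--433.

\end{enumerate}

\end{document}
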